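\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\stepcounter{paraga}\noindent{\bf\arabic{paraga}.}\ }
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\covol}{covol}

\title{\textbf{Quantum Nekhoroshev theory by periodic approximations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Nekhoroshev's theorem for the quantization of an analytic, steep, nearly integrable Hamiltonian. The estimates require no non-resonance condition, are uniform as Planck's constant tends to zero, and have the exponents found in the classical case by Guzzo, Chierchia and Benettin. The proof carries the successive periodic approximations of Bounemoura and Niederman from classical solutions over to chains of matrix elements. Planck's constant has to be slightly smaller than the square root of the size of the perturbation, and an example shows that in the convex case this restriction is nearly optimal.
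\end{abstract}

\section{Introduction}

\paraga Let $B$ be a ball in $\R^n$, and consider on $\T^n\times B$ an analytic Hamiltonian
\[ H(\theta,I)=h(I)+f(\theta,I),\qquad |f|\le\eps. \]
If $h$ is \emph{steep}, which is a generic property (\cite{Nek73}), Nekhoroshev's theorem (\cite{Nek77}) states that all solutions satisfy
\begin{equation}\label{classical}
|I(t)-I(0)|\le C\eps^{b},\qquad |t|\le\exp(c\eps^{-a}).
\end{equation}
For quasi-convex $h$ one can take $a=b=1/(2n)$ (\cite{LN92}, \cite{Pos93}), and $a$ can be brought close to $1/(2(n-2))$ at the expense of $b$ (\cite{BM11}, \cite{ZZ17}). For a general steep function, with steepness indices $\alpha_1,\dots,\alpha_{n-1}$, the best published exponents are those of Guzzo, Chierchia and Benettin (\cite{GCB16}):
\begin{equation}\label{exponents}
a=\frac1{2n\bar\alpha},\qquad b=\frac a{\alpha_{n-1}},\qquad \bar\alpha=\alpha_1\cdots\alpha_{n-2}.
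\end{equation}

\paraga After quantization the actions take their values in a lattice of mesh $\hbar$, and $H$ becomes a matrix $\hat H$ indexed by this lattice. The basic example is the operator $-\hbar^2\Delta/2+\eps V(\theta)$ on $\T^n$, written in the Fourier basis. One may then ask whether the group $e^{-it\hat H/\hbar}$ confines the actions as in~\eqref{classical}, for all initial states and with constants independent of $\hbar$. The quantum counterparts of Nekhoroshev stability and of Arnold diffusion have been explored by physicists (\cite{FFS16}, \cite{DIM02}), but to our knowledge this question has remained open, even for the operator just mentioned.

\paraga There are three kinds of partial answers. First, Egorov's theorem compares the quantum and the classical evolutions up to times of order $|\log\hbar|$ (\cite{BR02}). It reaches the time scale in~\eqref{classical} only when $\hbar$ is doubly exponentially small.

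Next, quantum normal forms with exponentially small remainders are known in non-resonant situations: for Diophantine harmonic oscillators (\cite{BV90}, \cite{BGP99}) and along KAM tori (\cite{Pop00}). They say nothing about states lying in resonant zones.

Finally, resonances of all multiplicities have been treated in the study of the growth of Sobolev norms, starting with Bourgain (\cite{Bou99}, see also \cite{BLM22}). The work closest to ours is that of Bambusi and Langella (\cite{BL22}), who quantized Nekhoroshev's decomposition into resonant blocks. For a homogeneous steep $h$ and a smooth, possibly time-dependent, perturbation of lower order, they proved that Sobolev norms grow more slowly than any power of time. This is a high energy regime. In semiclassical terms, $\eps$ is a fixed power of $\hbar$ and the times obtained are arbitrary powers of $1/\hbar$. Here we want independent parameters $\eps$ and $\hbar$, and the exponential times of the classical theory.

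\paraga Three difficulties appear. The classical proofs in the steep case follow a solution and change coordinates according to the resonances it meets, whereas a wave function occupies many resonant zones at once. Then, a remainder of norm $\delta$ may change the propagator by $\delta|t|/\hbar$, so an exponentially small remainder gives nothing by itself as $\hbar\to0$. Lastly, the quantum actions move by jumps, and may cross regions that no classical solution crosses.

\paraga We shall use the strategy of Bounemoura and Niederman (\cite{BN12}), which builds on Lochak (\cite{Loc92}) and Niederman (\cite{Nie04}). Call a vector $T$-periodic if its product with $T$ is an integer vector. Where the frequency $\nabla h$ is close to a periodic vector, averaging prevents the actions from drifting in the direction of that vector. If they drift in the remaining directions, steepness forces the frequency to acquire a sizeable component along these directions. Dirichlet's theorem then supplies a new periodic vector, independent of the previous ones, and one more direction is lost. After $n$ steps none is left.

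In \cite{BN12} each periodic vector is chosen along a given solution and comes with its own change of coordinates. We perform a single unitary transformation instead, after which the Hamiltonian is averaged with respect to all the relevant periodic vectors at the same time. The induction of \cite{BN12} can then be run along the \emph{chains} of lattice points joined by non-negligible matrix elements. By choosing the least possible period at each step, we obtain the exponents~\eqref{exponents}. Writing $\one_X$ for the projection onto the states whose actions lie in $X$, the result reads as follows.

\begin{theorem}\label{intro}
Let $h$ be analytic and steep, let $a,b$ be given by~\eqref{exponents}, and assume that $0<\hbar\le\eps^{\frac12+a}$. If $X$ lies in the ball concentric with $B$ of half its radius, and if $Y$ is at distance at least $C\eps^b$ from $X$, then
\[ \big\|\one_Y\,e^{-it\hat H/\hbar}\,\one_X\big\|\le C(1+|t|)\exp(-c\eps^{-a}),\qquad t\in\R, \]
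with constants $c,C>0$ independent of $f$, $\eps$ and $\hbar$.
\end{theorem}

This is a special case of Theorem~\ref{main} below. Some restriction on $\hbar$ is needed. For convex $h$ ours reads $\hbar\le\eps^{\frac12+\frac1{2n}}$, and Theorem~\ref{drift} shows that for $n\ge5$ the conclusion fails when $\hbar=\eps^\beta$ with $0<\beta<\frac12-\frac3{2n}$.

\section{Statement of results}

\subsection{Set-up and results}

\paraga Let $n\ge2$ and $\T^n=\R^n/(2\pi\Z)^n$. We write $|\cdot|$ for the Euclidean or Hermitian norm and for the associated matrix norm, $d$ for the distance, and $\Pi_\Lambda$ for the orthogonal projection onto a subspace $\Lambda$. We fix $I_*\in\R^n$ and denote by $B_\rho$ the open real ball of centre $I_*$ and radius $\rho$. Given $R>0$, $0<s\le1$ and $M\ge1$, our Hamiltonian is holomorphic on
\[ \mathcal D=\{(\theta,I)\;|\;|\im\theta|<s,\ d(I,B_R)<s\}, \]
real for real arguments, and satisfies on $\mathcal D$
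\begin{equation}\label{Ham}\tag{$*$}
\begin{cases}
H(\theta,I)=h(I)+f(\theta,I),\\
|h|,\ |\nabla h|,\ |\nabla^2h|\le M,\qquad |f|\le\eps\le1.
\end{cases}
\end{equation}
We put $\omega=\nabla h$. A subscript $k\in\Z^n$ denotes a Fourier coefficient in $\theta$, so that $|f_k(I)|\le\eps e^{-s|k|}$. We use Nekhoroshev's definition of steepness, as in \cite{GCB16}.

\begin{definition}
The function $h$ is steep on $B_R$, with indices $\alpha_1,\dots,\alpha_{n-1}\ge1$, if there is $\mu\in(0,s/2)$ such that $|\omega|\ge\mu$ on $B_R$ and
\begin{equation}\label{steep}
\max_{0\le\eta\le\xi}\ \min_{u\in\Lambda,\,|u|=\eta}|\Pi_\Lambda\omega(I+u)|\ge\mu\,\xi^{\alpha_j}
\end{equation}
for all $I\in B_R$, all $\xi\in(0,\mu]$ and all subspaces $\Lambda\perp\omega(I)$ of dimension $j\in\{1,\dots,n-1\}$.
\end{definition}

In the quasi-convex case all the indices equal one. For $n=2$ the product $\bar\alpha$ is empty and equals one.

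\paraga Let $\hbar>0$, let $\cL$ be a translate of $\hbar\Z^n$, and let $(e_x)_{x\in\cL}$ be the canonical basis of $\ell^2(\cL)$. A function on $\cL$, such as the indicator $\one_X$ of a set $X\subseteq\R^n$, acts on $\ell^2(\cL)$ by multiplication. Since $H$ is only given locally, we prescribe the Weyl matrix elements inside $B_R$ and ask very little elsewhere.

\begin{definition}\label{quant}
A self-adjoint operator $\hat H$ on $\ell^2(\cL)$ is a quantization of $H$ if, for every $x\in\cL\cap B_R$, the vector $e_x$ lies in its domain and, for $y=x+\hbar k$,
\[ \langle e_y,\hat He_x\rangle=H_k\Big(\frac{x+y}2\Big)\ \text{ if }y\in B_R,\qquad
|\langle e_y,\hat He_x\rangle|\le\eps e^{-s|k|}\ \text{ if }y\notin B_R. \]
\end{definition}

This includes $-\hbar^2\Delta/2+\eps V$ for analytic $V$ with $|V|\le 1$ on the strip, and the Weyl quantization on $\T^n$ of any Hamiltonian~\eqref{Ham} cut off outside $B_R$. It also includes coupled spins away from their poles: for a spin $j$ and $\hbar=(j+\frac12)^{-1}$, the operator $\hbar S^+$ has the symbol $\sqrt{1-I^2}\,e^{i\theta}$. As our constants depend on $f$ only through~\eqref{Ham}, the perturbation may depend on $\hbar$.

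\paraga Here is our main result.

\begin{theorem}\label{main}
Let $H$ be as in~\eqref{Ham}, with $h$ steep on $B_R$. There are constants $c,C>0$, depending only on $n,R,s,M,\mu$ and the steepness indices, with the following property. Let $\hbar>0$, let $\hat H$ be a quantization of $H$, and let
\begin{equation}\label{K}
0<K\le c\,\min\Big\{\eps^{-\frac1{2n\bar\alpha}},\ \hbar^{-\frac1{n\bar\alpha+1}}\Big\}.
\end{equation}
If $X\subseteq B_{R/2}$ and $Y\subseteq\R^n$ satisfy $d(X,Y)\ge3K^{-1/\alpha_{n-1}}$, then
\begin{equation}\label{estimate}
\big\|\one_Y\,e^{-it\hat H/\hbar}\,\one_X\big\|\le C(1+|t|)\,e^{-cK},\qquad t\in\R.
\end{equation}
\end{theorem}

When $\hbar\le\eps^{\frac12+a}$ the minimum in~\eqref{K} equals $\eps^{-a}$, and Theorem~\ref{intro} follows. Another consequence is that an eigenfunction cannot be spread in the actions unless the level spacing is exponentially small.

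\begin{corollary}
Under the same assumptions, let $E$ be a simple eigenvalue of $\hat H$, at distance at least $\Delta>0$ from the rest of the spectrum, with normalized eigenfunction $\psi$. Then, with another constant $C$,
\[ \|\one_X\psi\|\,\|\one_Y\psi\|\le C(1+\hbar/\Delta)\,e^{-cK}. \]
\end{corollary}

\begin{proof}
Fix a smooth function $F$ supported in $(-1,1)$ with $F(0)=1$. The left-hand side is the norm of $\one_YF((\hat H-E)/\Delta)\one_X$. Write $F$ as the Fourier integral of a Schwartz function and apply~\eqref{estimate}.
\end{proof}

\paraga For very small $\eps$, the time given by Theorem~\ref{main} in the convex case is $\exp(c\hbar^{-1/(n+1)})$, much less than the time $\exp(c/\hbar)$ usually associated with tunnelling. This reflects an actual instability.

\begin{theorem}\label{drift}
Let $n\ge5$, $h(I)=\frac12I\cdot I$, $I_*=(1,1,0,\dots,0)$, $R=s=1$ and $\cL=\hbar\Z^n$. For every sufficiently small $\hbar$ and every $\eps\in(0,1]$ there exist $f$ as in~\eqref{Ham}, a quantization $\hat H$ of $h+f$, points $x,y\in\cL\cap B_{1/2}$ with $|x-y|\ge1/20$, and a time
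\[ 0<t\le\eps^{-1}\exp\Big(C\hbar^{-\frac1{n-3}}|\log\hbar|\Big),\qquad C=C(n), \]
such that $|\langle e_y,e^{-it\hat H/\hbar}e_x\rangle|=1$.
\end{theorem}

If $\hbar=\eps^\beta$ with $0<\beta<(n-3)/(2n)$, the logarithm of this bound is $o(\eps^{-1/(2n)})$. The quantum state thus travels a distance of order one while all classical solutions of the same Hamiltonian are still confined.

\subsection{Comments and prospects}

\paraga Letting $\hbar\to0$ in Theorem~\ref{intro}, with $t$ and $\eps$ fixed, one recovers~\eqref{classical} with the exponents~\eqref{exponents}, by Egorov's theorem. So $a$ and $b$ cannot be improved here without improving the classical result. It also follows that periodic approximations suffice to reach these exponents. Those of \cite{BN12}, which were not optimized, are much smaller.

\paraga In the convex case, Theorems~\ref{main} and~\ref{drift} place the best exponent of $1/\hbar$ in~\eqref{K} between $1/(n+1)$ and $1/(n-3)$. We do not know its exact value, and we have no comparable example for larger steepness indices. We do not treat neighbourhoods of elliptic equilibria, nor the refinements of \cite{BM11} and \cite{ZZ17}.

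\paraga Section~\ref{s3} proves Theorem~\ref{main}, apart from a normal form which is constructed in Appendix~\ref{appA}. Theorem~\ref{drift} is proved in Appendix~\ref{appB}. From \cite{BN12} we take a method but use no statement.

\paraga In Section~\ref{s3}, the letters $c,C$ denote positive constants with the same dependence as in Theorem~\ref{main}, which may change from line to line. We write $u\lesssim v$ for $u\le Cv$.

\section{Proof of Theorem~\ref{main}}\label{s3}

Let $\kappa\in(0,1]$ be a small constant, to be fixed in Proposition~\ref{short}, and set
\[ r=(\kappa K^{-n})^{\bar\alpha},\qquad \varrho=K^{-1/\alpha_{n-1}}. \]
If the constant in~\eqref{K} is small enough, then
\begin{equation}\label{standing}
\eps\le r^2,\qquad 2M\hbar K\le r.
\end{equation}
We may assume that $K$ exceeds any given constant, since otherwise~\eqref{estimate} is trivial. In particular $r\le K^{-2}$, $\hbar\le K^{-3}$ and $\varrho\ge K^{-1}$.

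The analytical part shows that~\eqref{estimate} holds as soon as $X$ and $Y$ are separated by a Lipschitz function on $\cL$ which does not vary along resonant transitions. The geometric part constructs such a function.

\subsection{Analytical part}

\paraga A \emph{symbol} is a series $p=\sum_kp_k(I)e^{ik\cdot\theta}$ with $\sum_k\sup_{\R^n}|p_k|<\infty$. It defines an operator
\[ \Op(p)e_x=\sum_kp_k(x+\hbar k/2)\,e_{x+\hbar k}, \]
which is self-adjoint if $p$ is real. We shall often use that a matrix whose entries at the places $(x+\hbar k,x)$ are bounded by $m_k$ has norm at most $\sum_km_k$. Thus $\Op(p)$ is bounded, and for a bounded Lipschitz function $\varphi$ on $\cL$,
\begin{equation}\label{comm}
\|[\Op(p),\varphi]\|\le\hbar\operatorname{Lip}(\varphi)\sum_k|k|\sup|p_k|.
\end{equation}
The operators $W_{k,\xi}=\Op(e^{i(k\cdot\theta+\xi\cdot I)})$, for $k\in\Z^n$ and $\xi\in\R^n$, are unitary, and $W_{k,\xi}W_{k',\xi'}$ equals $W_{k+k',\xi+\xi'}$ up to a phase.

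\paraga We first replace $H$ by a global symbol, analytic in a thin tube. Fix a function $\zeta:\R^n\to[0,1]$ of Gevrey class $2$, equal to $1$ on $B_R$ and supported in $B_{R+s/2}$.

\begin{lemma}\label{split}
One can write $\zeta H=h^\flat(I)+f^\flat+H^\sharp$ with real symbols such that:
\begin{itemize}
\item[$(i)$] $h^\flat$ and $f^\flat$ are entire in $I$, and $|h^\flat|+|\nabla^2h^\flat|\lesssim1$, $|f^\flat_k|\lesssim\eps e^{-s|k|}$ for $|\im I|<2r$;
\item[$(ii)$] $|\nabla h^\flat-\omega|\le r/4$ on $B_R$;
\item[$(iii)$] $H^\sharp=\sum_k\int m(k,\xi)e^{i(k\cdot\theta+\xi\cdot I)}d\xi$, where $\sum_k\int(1+|k|+|\xi|)|m(k,\xi)|\,d\xi\lesssim re^{-cK}$.
\end{itemize}
\end{lemma}

\begin{proof}
By Cauchy's inequalities, the functions $\zeta h$ and $\eps^{-1}e^{s|k|}\zeta f_k$ have derivatives of order $l$ bounded by $C^{l+1}(l!)^2$. They are supported in a fixed ball, so their Fourier transforms in $I$ are bounded by $C\exp(-c|\xi|^{1/2})$. Define $h^\flat$ and $f_k^\flat$ by restricting the inverse Fourier integrals of $\zeta h$ and $\zeta f_k$ to $|\xi|\le1/r$. Then $|e^{i\xi\cdot I}|\le e^2$ in the tube, which gives $(i)$. The quantities in $(ii)$ and $(iii)$ are at most $C\exp(-cr^{-1/2})$, and $r^{-1/2}\ge K$ is large.
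\end{proof}

\paraga For a function $h$ defined on all of $\R^n$, the quantum substitute for $k\cdot\nabla h(I)$ is
\begin{equation}\label{Omega}
\Omega_k(I)=\frac{h(I+\hbar k/2)-h(I-\hbar k/2)}\hbar=\int_{-1/2}^{1/2}k\cdot\nabla h(I+t\hbar k)\,dt.
\end{equation}
Our normal form is global, and needs no non-degeneracy.

\begin{proposition}\label{normal}
Let $0<\sigma\le1$, $M_1\ge1$, $0<r\le1$ and $\hbar>0$. Let $h(I)$ and $f$ be real symbols, holomorphic in the tube $|\im I|<2r$, where they satisfy
\[ |\nabla^2h|\le M_1,\qquad \sum_ke^{3\sigma|k|}\sup|f_k|\le M_1r^2. \]
Then there are a unitary operator $U$ and constants $c_1,C_1>0$, the latter depending only on $n,\sigma,M_1$, such that:
\begin{itemize}
\item[$(a)$] $U\Op(h+f)U^*=\Op(h+g)$, where
\[ |g_k(I)|\le C_1r^2\exp\big(-c_1|k|-c_1|\Omega_k(I)|/r\big),\qquad I\in\R^n; \]
\item[$(b)$] $\|\one_{Z'}U\one_Z\|\le\exp\big((C_1r-\sigma d(Z,Z'))/\hbar\big)$ for all $Z,Z'\subseteq\cL$;
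\item[$(c)$] if $|k|\le1$ and $|\xi|\le1$, then $UW_{k,\xi}U^*=\Op(p)$ with $\sum_l|l|\sup|p_l|\le C_1$.
\end{itemize}
\end{proposition}

The proof is in Appendix~\ref{appA}. By Lemma~\ref{split} and~\eqref{standing}, the proposition applies to $h^\flat+f^\flat$ with $\sigma=s/4$. In the rest of this section $U$, $g$ and $\Omega_k$ refer to this Hamiltonian.

To see the link with periodic averaging, suppose that $\gamma\in\Z^n$ and $T>0$ satisfy $|T\omega(I)-\gamma|\le1/(4K)$ and $TKr\le1/4$. If $k\cdot\gamma\ne0$, then either $|k|>K$ or $|k\cdot\omega(I)|>Kr$, and we shall see that $g_k(I)$ is exponentially small in both cases. So at $I$, up to a negligible error, $g$ equals its average along the periodic vector $\gamma/T$, whichever such vector is chosen.

\paraga We now draw the dynamical consequence of the normal form.

\begin{definition}
A step is a pair of points of $\cL$. The step $(x,x+\hbar k)$ is resonant if both ends lie in $B_R$ and
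\[ |k|\le K,\qquad |k\cdot\omega(x+\hbar k/2)|\le Kr. \]
\end{definition}

This notion is symmetric in the two ends, and resonant steps have length at most $r$.

\begin{proposition}\label{dyn}
Let $\varphi:\cL\to[0,1]$ be $r^{-1}$-Lipschitz and supported in $B_{3R/4}$, with equal values at the two ends of each resonant step. Assume that $\varphi(x)=1$ if $d(x,X)<\varrho$ and $\varphi(x)=0$ if $d(x,Y)<\varrho$. Then~\eqref{estimate} holds.
\end{proposition}

\begin{proof}
Let $\Phi_1=U^*\varphi U$. We first show that
\begin{equation}\label{comm1}
\|[\Op(\zeta H),\Phi_1]\|\lesssim\hbar e^{-cK}.
\end{equation}
Since $\Op(h^\flat)$ is diagonal, $[\Op(h^\flat+f^\flat),\Phi_1]=U^*[\Op(g),\varphi]U$. The entries of $[\Op(g),\varphi]$ are
\[ g_k(I)\big(\varphi(x)-\varphi(x+\hbar k)\big),\qquad I=x+\hbar k/2. \]
Consider a non-zero entry with $|k|\le K$. One end of the step lies in $B_{3R/4}$, hence both lie in $B_R$. The step is not resonant, so $|k\cdot\omega(I)|>Kr$. By~\eqref{Omega}, Lemma~\ref{split}$(ii)$ and~\eqref{standing},
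\[ |\Omega_k(I)-k\cdot\omega(I)|\le K(r/4+M\hbar K/2)\le Kr/2, \]
and therefore $|\Omega_k(I)|\ge Kr/2$. By $(a)$, all entries, including those with $|k|>K$, are thus at most $C_1\hbar r|k|e^{-c_1(|k|+K)/2}$. This gives $\|[\Op(g),\varphi]\|\lesssim\hbar e^{-cK}$.

Next, $(c)$ and~\eqref{comm} give $\|[W_{k,\xi},\Phi_1]\|\lesssim\hbar/r$ for $|k|,|\xi|\le1$. Up to a phase, a general $W_{k,\xi}$ is a product of at most $C(1+|k|+|\xi|)$ such unitary operators, so
\[ \|[W_{k,\xi},\Phi_1]\|\lesssim(1+|k|+|\xi|)\hbar/r. \]
By Lemma~\ref{split}$(iii)$ we get $\|[\Op(H^\sharp),\Phi_1]\|\lesssim\hbar e^{-cK}$, and~\eqref{comm1} is proved.

To pass to $\hat H$, let $P=\one_{B_{7R/8}}$ and $\Phi=P\Phi_1P$. By $(b)$, which also holds for $U^*$, we have $\|\Phi-\Phi_1\|\lesssim e^{-c/\hbar}$. By Definition~\ref{quant}, the entries of $(\hat H-\Op(\zeta H))P$ vanish unless $\hbar|k|\ge R/8$, and are bounded by $2\eps e^{-s|k|}$. So this operator also has norm $\lesssim e^{-c/\hbar}$. The self-adjoint operator $\Phi$ has finite rank and range in the domain of $\hat H$, and on this domain $[\hat H,\Phi]=\hat H\Phi-(\hat H\Phi)^*$. As $\|\Op(\zeta H)\|\lesssim1$, we obtain
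\[ \|[\hat H,\Phi]\|\lesssim\hbar e^{-cK}+e^{-c/\hbar}. \]
Since $\hbar\le K^{-3}$, the first term absorbs the second after decreasing $c$. Writing $V_t=e^{-it\hat H/\hbar}$, Duhamel's formula yields $\|[V_t,\Phi]\|\lesssim|t|e^{-cK}$.

Finally, $(b)$ and the assumptions on $\varphi$ bound both $\|(1-\Phi_1)\one_X\|$ and $\|\one_Y\Phi_1\|$ by $\exp((C_1r-\sigma\varrho)/\hbar)\le e^{-cK}$. Similar bounds follow for $\Phi$. We conclude with the identity
\[ \one_YV_t\one_X=\one_YV_t(1-\Phi)\one_X+\one_Y[V_t,\Phi]\one_X+\one_Y\Phi V_t\one_X.\qedhere \]
\end{proof}

\subsection{Geometric part}

In this part, constants are independent of $\kappa$ until it is fixed.

\paraga The objects that replace classical solutions are the following.

\begin{definition}
A chain is a finite sequence $x_0,\dots,x_\ell$ in $\cL\cap B_R$ such that the non-resonant steps among the $(x_i,x_{i+1})$ have total length at most $r$. It is directed by a subspace $\Lambda$ if $x_{i+1}-x_i\in\Lambda$ for each of its resonant steps.
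\end{definition}

All steps of a chain have length at most $r$, and any block of consecutive points of a chain is a chain. Non-resonant steps are allowed in order to make $\varphi$ Lipschitz, which is what gives uniformity in $\hbar$. Steepness enters only through the next lemma. The tilting of $\Lambda$ in its proof is as in \cite{GCB16}.

\begin{lemma}\label{lsteep}
There is a constant $\delta_0>0$ with the following property. Let $r\le\delta\le\delta_0$, and consider a chain directed by a subspace $\Lambda$ of dimension $j\in\{1,\dots,n-1\}$. If $|\Pi_\Lambda\omega|\le\delta$ at all its points, then its diameter is $\lesssim\delta^{1/\alpha_j}$.
\end{lemma}

\begin{proof}
The vector $\omega(x_0)-\Pi_\Lambda\omega(x_0)$ is orthogonal to $\Lambda$ and makes an angle $\lesssim\delta$ with $\omega(x_0)$. A rotation by this angle therefore maps $\Lambda$ to a subspace $\tilde\Lambda\perp\omega(x_0)$ with $|\Pi_{\tilde\Lambda}-\Pi_\Lambda|\lesssim\delta$.

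Let $z$ run over the polygonal line through the chain. Then $|\Pi_\Lambda\omega(z)|\le\delta+Mr$ and $d(z-x_0,\Lambda)\le r$. Hence $u(z)=\Pi_{\tilde\Lambda}(z-x_0)$ satisfies, for some constant $C'$,
\[ |x_0+u(z)-z|\le C'\delta,\qquad |\Pi_{\tilde\Lambda}\omega(x_0+u(z))|\le C'\delta. \]
Put $\xi=(2C'\delta/\mu)^{1/\alpha_j}$, which is at most $\mu$ if $\delta_0$ is small. If $|u(z)|$ reached $\xi$, it would take all values in $[0,\xi]$. The left-hand side of~\eqref{steep}, for $x_0$ and $\tilde\Lambda$, would then be at most $C'\delta<\mu\xi^{\alpha_j}$, which is impossible. So $|z-x_0|\le\xi+C'\delta$ for all $z$.
\end{proof}

\paraga Let $\Lambda$ be a subspace of dimension $j$ spanned by integer vectors. Then $\Gamma_\Lambda=\Pi_\Lambda\Z^n$ is the lattice of $\Lambda$ dual to $\Lambda\cap\Z^n$. In particular its covolume is at most $1$, and $k\cdot\gamma\in\Z$ for $k\in\Lambda\cap\Z^n$ and $\gamma\in\Gamma_\Lambda$. Set
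\[ w_j=\frac{4^{j-n}}{8K},\qquad v(\Lambda)=K^j\covol(\Gamma_\Lambda),\qquad v(\{0\})=1. \]
We call $\Lambda$ \emph{admissible} if all non-zero vectors of $\Gamma_\Lambda$ have length at least $w_j$. The balls of radius $w_j/2$ centred on $\Gamma_\Lambda$ are then disjoint, so
\begin{equation}\label{v}
v_0\le v(\Lambda)\le K^j
\end{equation}
for some $v_0=v_0(n)>0$. Weighting a resonance by the volume of its lattice is an idea of P\"oschel (\cite{Pos93}), also used in \cite{GCB16}.

In the next lemma one should think of $\Lambda^\perp$ as the span of the periodic vectors already chosen, and of $\gamma/T$ as the projection of the new one.

\begin{lemma}\label{dirichlet}
Let $\Lambda$ be admissible, of dimension $j\ge1$, and let $\nu\in\Lambda\setminus\{0\}$. There exist $T>0$ and $\gamma\in\Gamma_\Lambda\setminus\{0\}$ such that $\Lambda'=\Lambda\cap\gamma^\perp$ is admissible and
\[ |T\nu-\gamma|\le\frac{w_j}2,\qquad \frac{|\gamma|}2\le T|\nu|\le\frac{3|\gamma|}2,\qquad v(\Lambda')=\frac{v(\Lambda)}{K|\gamma|}. \]
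\end{lemma}

\begin{proof}
By Dirichlet's box principle there are arbitrarily large $T$ with $d(T\nu,\Gamma_\Lambda)\le w_j/2$. So the closed set of those $T\ge0$ with $d(T\nu,\Gamma_\Lambda\setminus\{0\})\le w_j/2$ is non-empty, and it does not contain $0$. Let $T$ be its \emph{least} element and $\gamma$ a corresponding lattice vector. The bounds on $T|\nu|$ follow from $|\gamma|\ge w_j$.

We claim that every $\gamma'\in\Gamma_\Lambda$ with $d(\gamma',\R\gamma)\le w_j/4$ belongs to $\Z\gamma$. After subtracting an element of $\Z\gamma$ and possibly changing sign, we have $\gamma'=t\gamma+e$ with $0\le t\le1/2$ and $|e|\le w_j/4$. Then $|tT\nu-\gamma'|\le w_j/2$, and the minimality of $T$ forces $\gamma'=0$.

The subspace $\Lambda'$ is spanned by integer vectors, because $\gamma$ is the projection of an integer vector. By the claim, $\gamma$ is primitive, and $\Gamma_{\Lambda'}=\Pi_{\Lambda'}\Gamma_\Lambda$ has no non-zero vector shorter than $w_j/4=w_{j-1}$. So $\Lambda'$ is admissible and $\covol(\Gamma_\Lambda)=|\gamma|\covol(\Gamma_{\Lambda'})$.
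\end{proof}

\paraga We now run the induction. Define $r_1=r$ and $r_{j+1}=r_j^{1/\alpha_j}$ for $1\le j\le n-2$, so that
\[ r=r_1\le\dots\le r_{n-1}=\kappa K^{-n}. \]

\begin{proposition}\label{induction}
There are constants $D_j$ and $A_j$ such that, if $\kappa$ is small enough, every chain directed by an admissible subspace $\Lambda$ of dimension $j$ has the following properties.
\begin{itemize}
\item[$(P_j)$] If $0\le j\le n-2$, its diameter is at most $D_jv(\Lambda)r_{j+1}$.
\item[$(Q_j)$] If $1\le j\le n-1$, either $|\Pi_\Lambda\omega|\le A_jv(\Lambda)r_j$ at all its points, or its diameter is at most $A_jv(\Lambda)r_j$.
\end{itemize}
Moreover $r\le A_jv(\Lambda)r_j\le\delta_0$ for $1\le j\le n-1$.
\end{proposition}

\begin{proof}
Property $(P_0)$ holds with $D_0=1$, by the definition of a chain. Assume $(P_{j-1})$ for some $j\le n-1$, and put
\[ A_j=\frac{12M\,(D_{j-1}+v_0^{-1})}{Kw_j}. \]
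This is a constant, since $Kw_j=4^{j-n}/8$. By~\eqref{v} we have $r\le A_jv(\Lambda)r_j\le A_j\kappa$, which gives the last assertion.

\medskip
\textit{Proof of $(Q_j)$.} Suppose that at some point $x$ of the chain the vector $\nu=\Pi_\Lambda\omega(x)$ satisfies $|\nu|>A_jv(\Lambda)r_j$. Take $T,\gamma,\Lambda'$ from Lemma~\ref{dirichlet}, and let $\rho=(8MKT)^{-1}$. Then
\begin{equation}\label{rho}
\rho\ge\frac{|\nu|}{12MK|\gamma|}\ge\frac{A_j}{12M}v(\Lambda')r_j\ge D_{j-1}v(\Lambda')r_j+r.
\end{equation}
Consider a resonant step of the chain, with vector $\hbar k\in\Lambda$, whose midpoint is within $\rho$ of $x$. We have $|k\cdot\nu|=|k\cdot\omega(x)|\le Kr+KM\rho\le2KM\rho$, hence
\[ |k\cdot\gamma|\le K|\gamma-T\nu|+T|k\cdot\nu|\le\tfrac1{16}+\tfrac14<1. \]
As $k\cdot\gamma$ is an integer, it vanishes, and so $k\in\Lambda'$.

Now move along the chain from $x$, in either direction. As long as the part already covered is directed by $\Lambda'$, it stays within $D_{j-1}v(\Lambda')r_j$ of $x$, by $(P_{j-1})$. By~\eqref{rho} the midpoint of the next step is within $\rho$ of $x$, so this step lies in $\Lambda'$ if it is resonant. Therefore the whole chain is directed by $\Lambda'$. Its diameter is at most
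\[ D_{j-1}v(\Lambda')r_j\le\frac{D_{j-1}}{Kw_j}v(\Lambda)r_j\le A_jv(\Lambda)r_j. \]

\textit{Proof of $(P_j)$, for $j\le n-2$.} In the second case of $(Q_j)$ it suffices to use $r_j\le r_{j+1}$. In the first case, Lemma~\ref{lsteep} bounds the diameter by a constant times $v(\Lambda)^{1/\alpha_j}r_{j+1}$, and $v(\Lambda)^{1/\alpha_j}\lesssim v(\Lambda)$ by~\eqref{v}.
\end{proof}

\paraga The first periodic vector is treated separately. Only the direction of the frequency matters for it, and this is why $\alpha_{n-1}$ does not appear in the exponent $a$.

\begin{proposition}\label{short}
If the constant $\kappa$ is small enough, every chain has diameter at most $\varrho$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{dirichlet} to the admissible space $\R^n$ and to $\nu=\omega(x_0)$. We get $T>0$ and $\gamma\in\Z^n$ such that $\Lambda=\gamma^\perp$ is admissible. With $\eta=(K|\gamma|)^{-1}\le K^{-1}$, we have
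\begin{equation}\label{top}
v(\Lambda)r_{n-1}=\kappa\eta,\qquad r\le\frac{\kappa\eta}{v_0},\qquad |\Pi_\Lambda\omega(x_0)|\le\frac{w_n}{2T}\le\frac\eta8|\omega(x_0)|.
\end{equation}

We show by induction on $i$ that $x_0,\dots,x_i$ is directed by $\Lambda$. Assume this for some $i<\ell$, and let $z$ be the midpoint of the next step. By $(Q_{n-1})$ and~\eqref{top}, either $|\Pi_\Lambda\omega(z)|\lesssim\kappa\eta$ or $|\omega(z)-\omega(x_0)|\lesssim\kappa\eta$. Since $|\omega|\ge\mu$, for small $\kappa$ we obtain in both cases
\[ |\Pi_\Lambda\omega(z)|\le\frac\eta4|\omega(z)|,\qquad r\le\frac\eta4|\omega(z)|. \]
Write $\omega(z)=t\gamma+\Pi_\Lambda\omega(z)$, so that $|t||\gamma|\ge\frac34|\omega(z)|$. If the step is resonant, with vector $\hbar k$, then
\[ |t|\,|k\cdot\gamma|\le Kr+K|\Pi_\Lambda\omega(z)|\le\frac{|\omega(z)|}{2|\gamma|}\le\frac23|t|. \]
Hence the integer $k\cdot\gamma$ vanishes, which completes the induction.

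So the whole chain is directed by $\Lambda$. By $(Q_{n-1})$ and Lemma~\ref{lsteep} its diameter is $\lesssim(\kappa\eta)^{1/\alpha_{n-1}}\le\kappa^{1/\alpha_{n-1}}\varrho$, which is enough when $\kappa$ is small.
\end{proof}

\paraga It remains to construct the function $\varphi$.

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $X$ is a non-empty subset of $\cL$. Let $X_1=\{x\in\cL\;|\;d(x,X)<\varrho\}$. For $x\in\cL$, let $\delta(x)$ be the infimum, over all finite sequences in $\cL$ leading from $X_1$ to $x$, of the total length of the non-resonant steps. Set
\[ \varphi(x)=\max\{0,\,1-\delta(x)/r\}. \]
This function is $r^{-1}$-Lipschitz, equals $1$ on $X_1$, and has equal values at the two ends of each resonant step.

If $\varphi(x)>0$, there is a sequence $x_0,\dots,x_\ell$ from $X_1$ to $x$ whose non-resonant steps have total length less than $r$. All its steps have length at most $r$. If $x_0,\dots,x_i$ lie in $B_R$ they form a chain, so $d(x_i,X)<2\varrho$ by Proposition~\ref{short}. Since $K$ is large, this gives $x_i\in B_{3R/4}$, and the next point lies in $B_R$. By induction, $d(x,X)<2\varrho$ and $x\in B_{3R/4}$. As $d(X,Y)\ge3\varrho$, all the assumptions of Proposition~\ref{dyn} hold, and~\eqref{estimate} follows.
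\end{proof}

\appendix

\section{Proof of the normal form}\label{appA}

We use continuous averaging in the sense of Treschev (see \cite{PT00}, and \cite{Xue15} for its use in Nekhoroshev theory), a close relative of the flow equations of Wegner (\cite{Weg94}). Usually the generator of the flow involves the sign of $k\cdot\omega$ for a fixed frequency $\omega$. We replace this sign by a bounded analytic function of $\Omega_k(I)/|k|$, so that a single flow serves for all actions. In this appendix, constants depend only on $n$, $\sigma$ and $M_1$.

\subsection{Preliminary estimates}

\paraga Dividing $I$ and $\hbar$ by $r$, and $h$ and $f$ by $r^2$, leaves the bound on $\nabla^2h$ unchanged and divides $\Omega_k$ by $r$. So it is enough to prove Proposition~\ref{normal} for $r=1$.

Matrix multiplication gives $\hbar^{-1}[\Op(p),\Op(q)]=\Op(\{p,q\})$, where
\begin{equation}\label{moyal}
\{p,q\}_m(I)=\frac1\hbar\sum_{k+l=m}\Big(p_k(I+\tfrac{\hbar l}2)\,q_l(I-\tfrac{\hbar k}2)-p_k(I-\tfrac{\hbar l}2)\,q_l(I+\tfrac{\hbar k}2)\Big).
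\end{equation}
In particular $\{h,q\}_k=\Omega_kq_k$. By~\eqref{Omega}, the function $\Omega_k$ is real on $\R^n$ and odd in $k$, and for $|\im I|<2$,
\begin{gather}
|\nabla\Omega_k|\le M_1|k|,\qquad|\im\Omega_k|\le2M_1|k|,\label{Om1}\\
\Omega_{k+l}(I)=\Omega_k(I\pm\tfrac{\hbar l}2)+\Omega_l(I\mp\tfrac{\hbar k}2).\label{Om2}
\end{gather}

\paraga Let $S(z)=z(1+z^2)^{-1/2}$. In the strip $|\im z|\le1/2$ we have $\re(1+z^2)\ge\max\{3/4,|z|^2\}$, so $S$ is holomorphic there, with $|S|\le1$, $|S'|\le2$ and $|(zS)'|\le3$. For $0\le\tau\le\tau_0=\sigma/(4M_1)$ define
\[ S^\tau_k(I)=S\Big(\frac{\tau\Omega_k(I)}{\sigma|k|}\Big),\qquad
N^\tau_k(I)=\sqrt{\sigma^2|k|^2+\tau^2(\re\Omega_k(I))^2}, \]
with $S_0^\tau=0$. By~\eqref{Om1} the argument of $S$ stays in the strip. Put $\lambda=6M_1/\sigma$. For $|\im I|<2$,
\begin{equation}\label{Sk}
|S_k^\tau|\le1,\qquad|\nabla S_k^\tau|\le\tfrac12,\qquad \re(\Omega_kS^\tau_k)\ge\partial_\tau N_k^\tau-\lambda\sigma|k|.
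\end{equation}
For the last inequality, note that the function $\Omega\mapsto\Omega S(\tau\Omega/(\sigma|k|))$ has derivative bounded by $3$, and takes the value $\partial_\tau N^\tau_k$ at $\Omega=\re\Omega_k$. For $0\le t\le\tau\le\tau_0$ we define operators on symbols by
\[ (S^\tau p)_k=S^\tau_kp_k,\qquad(\cE^{\tau,t}p)_k=\exp\Big(-\int_t^\tau\Omega_kS_k^u\,du\Big)p_k. \]

\paraga For $0<\rho\le2$ and symbols holomorphic in $|\im I|<\rho$, we use the two norms
\begin{align*}
|p|_{\rho,\tau}&=\sum_k\ \sup_{|\im I|<\rho}e^{\rho\sigma|k|+N^\tau_k(I)}\,|p_k(I)|,\\
\|p\|_{\rho,\tau}&=\sum_k\ \sup_{|\im I|<\rho}e^{\rho\sigma|k|+N^\tau_k(I)}\big(|\nabla p_k(I)|+(1+|k|)|p_k(I)|\big).
\end{align*}
They increase with $\rho$ and $\tau$, and our hypothesis reads $|f|_{2,0}\le M_1$.

\begin{lemma}\label{norms}
Let $0\le t\le\tau\le\tau_0$ and $d>0$. As long as all radii lie in $(0,2]$,
\begin{itemize}
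\item[$(i)$] $\|p\|_{\rho,\tau}\lesssim d^{-1}|p|_{\rho+d,\tau}$;
\item[$(ii)$] $\|S^\tau p\|_{\rho,\tau}\le2\|p\|_{\rho,\tau}$;
\item[$(iii)$] $|\cE^{\tau,t}p|_{\rho,\tau}\le|p|_{\rho+\lambda(\tau-t),t}$;
\item[$(iv)$] $|\{p,q\}|_{\rho,\tau}\le2\|p\|_{\rho,\tau}\|q\|_{\rho,\tau}$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $N^\tau_k$ is Lipschitz with constant $\tau M_1|k|\le\sigma|k|$. Hence the weight of radius $\rho$ at $I$ is at most the weight of radius $\rho+d$ at any $I'$ with $|I'-I|\le d$. Cauchy's inequality and the bound $(1+|k|)e^{-d\sigma|k|}\lesssim d^{-1}$ then give $(i)$. Items $(ii)$ and $(iii)$ follow from~\eqref{Sk}.

For $(iv)$, fix $k$, $l$ and $I$. Choose $\vartheta\in[-\pi/2,\pi/2]$ such that
\[ N^\tau_{k+l}(I)=\sigma|k+l|\cos\vartheta+\tau\re\Omega_{k+l}(I)\sin\vartheta, \]
and introduce the holomorphic function
\[ F(J)=p_k(J)\exp\big((\rho+\cos\vartheta)\sigma|k|+\tau\Omega_k(J)\sin\vartheta\big). \]
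Define $G$ in the same way from $q_l$ and $l$. By the Cauchy--Schwarz inequality, the modulus of the exponential is at most $e^{\rho\sigma|k|+N_k^\tau(J)}$. Since $\tau|\nabla\Omega_k|\le|k|$, both $|\nabla F|$ and $|k||F|$ are bounded in the tube by the $k$-th term of the sum $\|p\|_{\rho,\tau}$. The analogous bounds hold for $G$.

By~\eqref{Om2} and $|k+l|\le|k|+|l|$, the term $(k,l)$ of~\eqref{moyal}, multiplied by $e^{\rho\sigma|k+l|+N^\tau_{k+l}(I)}$, has modulus at most
\[ \frac1\hbar\Big|F(I+\tfrac{\hbar l}2)G(I-\tfrac{\hbar k}2)-F(I-\tfrac{\hbar l}2)G(I+\tfrac{\hbar k}2)\Big|. \]
The tube is invariant under real translations, so by the mean value inequality this is at most
\[ |l|\sup|\nabla F|\sup|G|+|k|\sup|F|\sup|\nabla G|. \]
Summing over $k$ and $l$ gives $(iv)$.
\end{proof}

\subsection{Proof of Proposition~\ref{normal}}

\paraga We look for real symbols $f^\tau$ with $f^0=f$ and
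\begin{equation}\label{flow}
\partial_\tau f^\tau=\{\chi^\tau,h+f^\tau\},\qquad\chi^\tau=S^\tau f^\tau.
\end{equation}
As $\{\chi^\tau,h\}_k=-\Omega_kS_k^\tau f_k^\tau$, the integral form of this equation is
\begin{equation}\label{duhamel}
f^\tau=\cE^{\tau,0}f+\int_0^\tau\cE^{\tau,t}\{S^tf^t,f^t\}\,dt.
\end{equation}
We solve it by the series $f^\tau=\sum_{m\ge1}f^{m,\tau}$, where
\[ f^{1,\tau}=\cE^{\tau,0}f,\qquad f^{m,\tau}=\sum_{i+j=m}\int_0^\tau\cE^{\tau,t}\{S^tf^{i,t},f^{j,t}\}\,dt, \]
and estimate its terms as in Nagumo's proof of the Cauchy--Kovalevskaya theorem. Since $S^\tau_k$ is real on $\R^n$ and odd in $k$, the operator $S^\tau$ maps real symbols to imaginary ones. It follows that all the $f^{m,\tau}$ are real.

By Lemma~\ref{norms} there is a constant $C_2$ such that, with $\rho_t=\rho+d+\lambda(\tau-t)$,
\begin{equation}\label{bilinear}
\|\cE^{\tau,t}\{S^tp,q\}\|_{\rho,\tau}\le C_2d^{-1}\|p\|_{\rho_t,t}\|q\|_{\rho_t,t}.
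\end{equation}
By $(i)$ and $(iii)$ there is also a constant $A$ such that $\|f^{1,\tau}\|_{\rho,\tau}\le A$ whenever $\rho+\lambda\tau<1$. Let $\beta_1=1$ and $\beta_m=\sum_{i+j=m}\beta_i\beta_j$. These are the Catalan numbers, so $\beta_m\le4^{m-1}$. We claim that, whenever $\delta=1-\rho-\lambda\tau>0$,
\[ \|f^{m,\tau}\|_{\rho,\tau}\le\beta_mA\Big(\frac{eAC_2\tau}\delta\Big)^{m-1}. \]
For $m\ge2$, use~\eqref{bilinear} with $d=\delta/m$, so that $1-\rho_t-\lambda t=\delta(1-1/m)$. The induction hypothesis gives
\[ \|f^{m,\tau}\|_{\rho,\tau}\le\frac{C_2m}\delta\,\beta_mA^2\Big(\frac{eAC_2}{\delta(1-1/m)}\Big)^{m-2}\frac{\tau^{m-1}}{m-1}, \]
and the claim follows from $(m/(m-1))^{m-1}\le e$.

Choose a constant $\tau_*\in(0,\tau_0]$ with $\lambda\tau_*\le1/4$ and $32eAC_2\tau_*\le1$. For $0\le\tau\le\tau_*$ the series converges, and
\begin{equation}\label{bound}
\|f^\tau\|_{1/2,\tau}\le2A,\qquad\|\chi^\tau\|_{1/2,\tau}\le4A.
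\end{equation}
By absolute convergence and Lemma~\ref{norms}$(iv)$, the sum solves~\eqref{duhamel} for real $I$.

Let us check the regularity in $\tau$, in the norm $\sum_k\sup_{\R^n}|p_k|$ and for fixed $\hbar$. In this norm the bracket is a bounded bilinear map, and the $\Omega_k$ are uniformly bounded on $\R^n$ because $h$ is. Hence $f^\tau$ and $\chi^\tau$ are Lipschitz in $\tau$, and $f^\tau$ is a $C^1$ solution of~\eqref{flow}.

\paraga The operators $\Op(\chi^\tau)$ are bounded, skew-adjoint and continuous in $\tau$. So the equation
\[ \partial_\tau U_\tau=\hbar^{-1}\Op(\chi^\tau)U_\tau,\qquad U_0=1, \]
defines unitary operators. By~\eqref{flow}, the derivative of $U_\tau^*\Op(h+f^\tau)U_\tau$ vanishes. We set $U=U_{\tau_*}$ and $g=f^{\tau_*}$. Since $N_k^{\tau_*}\ge\tau_*|\Omega_k|$ on $\R^n$, property $(a)$ follows from~\eqref{bound}.

\paraga For $(b)$ we use the exponential weights of Combes and Thomas (\cite{CT73}). Let $Z,Z'$ be non-empty, and put
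\[ \psi(x)=\sigma\hbar^{-1}\min\{d(x,Z),d(Z,Z')\}. \]
This function is bounded and $|\psi(x+\hbar k)-\psi(x)|\le\sigma|k|$. Since $N_k^\tau\ge\sigma|k|$, we get from~\eqref{bound}
\[ \|e^\psi\Op(\chi^\tau)e^{-\psi}-\Op(\chi^\tau)\|\le\sum_ke^{\sigma|k|}\sup_{\R^n}|\chi^\tau_k|\le4A. \]
As $\Op(\chi^\tau)$ is skew-adjoint, Gronwall's lemma gives $\|e^\psi Ue^{-\psi}\|\le e^{4A\tau_*/\hbar}$. This implies $(b)$, because $\psi=0$ on $Z$ and $\psi=\sigma d(Z,Z')/\hbar$ on $Z'$.

\paraga For $(c)$, let $p^0=e^{i(k\cdot\theta+\xi\cdot I)}$. The rescaling replaces $\xi$ by $r\xi$, so we still have $|k|,|\xi|\le1$ and $|p^0|_{1/2,0}\lesssim1$. We solve the linear equation $\partial_\tau p^\tau=\{\chi^\tau,p^\tau\}$ by its series of iterated integrals. By Lemma~\ref{norms} and~\eqref{bound}, there is a constant $C_3$ such that
\[ |\{\chi^\tau,q\}|_{\rho,0}\le C_3d^{-1}|q|_{\rho+d,0},\qquad\rho+d\le1/2. \]
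Taking $d=1/(4m)$, the $m$-th iterated integral has norm $|\cdot|_{1/4,0}$ at most
\[ \frac{(4mC_3\tau)^m}{m!}|p^0|_{1/2,0}\le(4eC_3\tau)^m|p^0|_{1/2,0}. \]
We may assume that $\tau_*$ was chosen with $8eC_3\tau_*\le1$, and then $|p^{\tau_*}|_{1/4,0}\lesssim1$. As before, $U_\tau^*\Op(p^\tau)U_\tau$ is constant, so $UW_{k,\xi}U^*=\Op(p^{\tau_*})$. This proves $(c)$ and the proposition.\qed

\section{Fast quantum drift}\label{appB}

Here we prove Theorem~\ref{drift}. We find a long path of lattice points with short steps on a level set of $h$, and then a perturbation which couples each point of the path to its neighbours and to nothing else. Constants depend only on $n$. We put
\[ L=n-3\ge2,\qquad\lambda=\hbar^{-1},\qquad q=\lambda^{1/L}. \]

\subsection{A path on a sphere}

\begin{lemma}\label{path}
For small $\hbar$ there are points $m^0,\dots,m^N\in\Z^n$ of equal norm, with distinct first coordinates and $N\le\lambda$, such that:
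\begin{itemize}
\item[$(i)$] $\hbar m^i\in B_{1/2}$ for all $i$, and $\hbar|m^N-m^0|\ge1/20$;
\item[$(ii)$] $|m^{i+1}-m^i|\lesssim q$;
\item[$(iii)$] for each $j\ge3$, the $j$-th coordinates of these points lie in an interval of length $\lesssim q$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix an integer $E\equiv1\pmod4$ with $|E-2\lambda^2|\le4$. Let $b_j=\lambda q^{2-j}$ for $2\le j\le L$, so that $b_L=q^2$, and let $b_{L+1}=0$. We let $m_1$ run through the even integers of $[\lambda,11\lambda/10]$ in increasing order, and complete each value to a vector of norm $\sqrt E$ as follows.

For $j=2,\dots,L+1$ put $E_j=E-m_1^2-\dots-m_{j-1}^2$. For $j\le L$, let $m_j\ge0$ be the largest even integer with $m_j^2\le E_j-b_{j+1}^2$. Then
\[ m_j=\sqrt{E_j-b_{j+1}^2}+O(1),\qquad0\le E_{j+1}-b_{j+1}^2\le4m_j+4. \]
By induction the construction is well defined, $m_j\lesssim b_j$, and $0\le E_j-b_j^2\lesssim b_{j-1}=qb_j$ for $3\le j\le L$. For these $j$ we deduce
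\[ m_j=\sqrt{b_j^2-b_{j+1}^2}+O(q), \]
where the main term does not depend on $m_1$. Finally $0\le E_{L+1}\lesssim q^2$ and $E_{L+1}\equiv1\pmod4$. By Legendre's theorem $E_{L+1}$ is a sum of three squares, and this provides the last three coordinates, which are $O(q)$.

This proves $(iii)$. When $m_1$ increases by $2$, the coordinate $m_2=(E-m_1^2-b_3^2)^{1/2}+O(1)$ changes by $O(1)$, whence $(ii)$. Also $\hbar m_1\in[1,1.1]$, $\hbar m_2\in[0.88,1.01]$ and $\hbar m_j=O(1/q)$ for $j\ge3$, whence $(i)$.
\end{proof}

\subsection{Proof of Theorem~\ref{drift}}

\paraga For each $i$ we construct a real polynomial $P_i$ with $P_i(m^l)=\delta_{il}$, as a product of $O(q)$ factors
\[ m\longmapsto\frac{m_j-z}{m_j^i-z},\qquad z\in\Z,\quad z\ne m^i_j,\quad|z|\lesssim\lambda. \]
By Lemma~\ref{path}$(iii)$, $O(q)$ such factors with $j\ge3$ suffice to make the product vanish at all the $m^l$ which differ from $m^i$ in one of the last $n-2$ coordinates. The remaining points share the same value of $m_1^2+m_2^2$. An integer $u\ge1$ has $O_\delta(u^\delta)$ representations as a sum of two squares, for every $\delta>0$, so there are $O(q)$ such points. Those other than $m^i$ are removed by factors with $j=1$.

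\paraga For $0\le i<N$ let $k^i=m^{i+1}-m^i$, and set
\begin{gather*}
F_i(I)=P_i(\lambda I-k^i/2)\,P_{i+1}(\lambda I+k^i/2),\\
f(\theta,I)=2\eta\sum_{i=0}^{N-1}\sqrt{(i+1)(N-i)}\;F_i(I)\cos(k^i\cdot\theta).
\end{gather*}
On $\mathcal D$ we have $|F_i|\le(C\lambda)^{Cq}$ and $|\cos(k^i\cdot\theta)|\le e^{Cq}$. So $|f|\le\eps$ if we take $\eta=\eps\exp(-Cq\log\lambda)$ with $C$ large. With $\zeta$ as in Lemma~\ref{split}, the operator $\hat H=h+\Op(\zeta f)$ is a quantization of $h+f$.

Write $u_l=e_{\hbar m^l}$, and $u_{-1}=u_{N+1}=0$. By construction,
\[ F_i\big(\hbar(m^l+k^i/2)\big)=\delta_{l,i},\qquad F_i\big(\hbar(m^l-k^i/2)\big)=\delta_{l,i+1}, \]
and therefore
\[ \Op(\zeta f)u_l=\eta\sqrt{(l+1)(N-l)}\,u_{l+1}+\eta\sqrt{l(N-l+1)}\,u_{l-1}. \]
The function $h$ is constant along the path. So the span of the $u_l$ is invariant, and on it $\hat H$ equals a constant plus $2\eta S^x$, where $S^x$ is the first component of a spin $N/2$, written in the eigenbasis of the third component. This choice of couplings comes from \cite{CDEL04}. The rotation $e^{-i\pi S^x}$ maps $u_0$ to $u_N$ up to a phase. The theorem follows with $x=\hbar m^0$, $y=\hbar m^N$ and $t=\pi\hbar/(2\eta)$.\qed

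\end{document}
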